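\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{notns}[thm]{Notations}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\D}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\mathbf p}
\newcommand{\hh}{\mathbf h}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{Free Boundary Regularity for Stationary Bingham Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
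\keywords{Bingham fluid, yield surface, free boundary, Nash--Moser iteration}
\subjclass[2020]{Primary: 35R35, 76A05. Secondary: 35J70, 49J40.}

\begin{document}

\begin{abstract}
We study the yield surface of the incompressible Bingham system
\[
\dv\Big(Eu+\frac{Eu}{|Eu|}\Big)-\nabla p+f=0,\qquad \dv u=0,
\]
with no symmetry assumption on the flow. In every dimension, we prove that flat, nondegenerate yield surfaces are smooth. For a compact plug in dimension two or three, closeness in $L^2$ to a classical flow with the same fluxes is enough: the plug does not break, and its boundary is smooth. In particular, the Poiseuille plug survives, with smooth boundary, every small periodic corrugation of a channel or circular pipe.

The proof flattens the yield surface, which is characteristic for the plastic part of the stress, and improves flatness by a Newton iteration. It rests on tame estimates for a singular Stokes system and on a Caccioppoli inequality valid inside the plug, where the stress is undetermined.
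\end{abstract}

\maketitle

\section{Introduction}

Let $O$ be an open subset of $\RR^d$, $d\ge2$, or of a quotient of $\RR^d$ by a discrete group of translations. Fix a smooth force $f$. We consider the stationary Bingham system
\begin{equation}\label{problem}
\begin{cases}
\dv T+f=0,\qquad \dv u=0,\\
\sigma:=\dev T=Eu+Z,\qquad |Z|\le1,\qquad Z:Eu=|Eu|,
\end{cases}
\qquad\text{in }O.
\end{equation}
Here $Eu$ is the symmetric gradient of the velocity, and the stress $T$ is symmetric. The viscosity and the yield stress have been normalized by scaling. A \emph{weak solution} is a field $u\in H^1_{\rm loc}$ for which such a $T\in L^2_{\rm loc}$ exists. Weak solutions are the local minimizers, among divergence-free fields, of
\[
\cJ(u)=\int\tfrac12|Eu|^2+|Eu|-f\cdot u .
\]
The fluid moves rigidly outside $\supp Eu$. The free boundary $\Gamma(u)=O\cap\D\supp Eu$ is called the \emph{yield surface}, and a rigid region carried by the flow is called a \emph{plug}.

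The variational theory goes back to Mosolov and Miasnikov \cite{MM} and to Duvaut and Lions \cite{DL}. Later regularity results concern the velocity. Fuchs and Seregin \cite{FS} obtained interior $H^2$ estimates and continuity or partial continuity of the strain rate. Fukao and Kashiwabara \cite{FK} reached the boundary under perfect slip. For the scalar equation of unidirectional flow, Tsubouchi \cite{Ts} proved $C^1$ regularity. These results do not describe $\Gamma(u)$, and we know of no regularity theorem for the yield surface of the full system \eqref{problem}.

Even the existence of a plug is delicate once the flow is not parallel. Lipscomb and Denn \cite{LD} argued that true plugs should not be expected in a channel of varying width; this is known as the lubrication paradox. An apparent plug may in fact be a \emph{pseudo-plug}, which deforms very slowly \cite{WB,BC}. Frigaard and Ryan \cite{FR} predicted, by an asymptotic construction, that a true plug does survive when the wall variation is small. See \cite{PFM,FFRR} for numerical and further asymptotic work. We prove this for all small periodic perturbations, as a consequence of a general regularity theorem.

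We call a solution \emph{classical} if it admits a stress $T\in C^\infty$ with $\nabla|\sigma|\ne0$ on $\{|\sigma|=1\}$. In that case $\Gamma(u)=\{|\sigma|=1\}$ is a smooth hypersurface, $u$ is smooth up to it from each side, and on the fluid side $|Eu|$ is comparable to the distance to $\Gamma(u)$. The one-dimensional model in $B_1$, with $f=0$ and $0<a\le1$, is
\[
u_0=a\,(x_d)_+^2\,e_1,\qquad T_0=(\sqrt2+2ax_d)\,e_1\odot e_d-ax_1I .
\]
Let $u_0$ be this or any other classical solution in $B_1$. We say that $u$ is \emph{$\eps$-flat} if
\begin{equation}\label{flat}
\|u-u_0\|_{L^2(B_1)}\le\eps,\qquad Eu=0\ \text{ in }B_1\cap\{\operatorname{dist}(\cdot,\supp Eu_0)>\eps\}.
\end{equation}
We say that $u$ is \emph{$M$-nondegenerate} if
\begin{equation}\label{nondeg}
\int_{B_r(x)}|Eu|^2\ge r^M\qquad\text{whenever }x\in\Gamma(u),\ r\le1/M,\ B_r(x)\subset B_1 .
\end{equation}
The exponent may be arbitrarily large, so \eqref{nondeg} only excludes vanishing faster than every power. Classical solutions satisfy it locally for large $M$.

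\begin{thm}\label{ThmA}
Let $d\ge2$, and let $u_0$ be classical in $B_1$ with $0\in\Gamma(u_0)$. There is $r_0>0$ and, for every $M\ge1$, an $\eps>0$ such that every $\eps$-flat, $M$-nondegenerate weak solution $u$ in $B_1$ is classical in $B_{r_0}$. In particular $\Gamma(u)\cap B_{r_0}$ is a $C^\infty$ graph. For every $k$, it converges to $\Gamma(u_0)$ in $C^k$ as $\eps\to0$.
\end{thm}

For a compact plug, neither \eqref{nondeg} nor the second half of \eqref{flat} is needed.

\begin{thm}\label{ThmB}
Let $d\in\{2,3\}$, let $u_0$ be classical in $O$, and let $K$ be a compact connected component of $\{|\sigma_0|\le1\}$. There are $\eps>0$ and a neighborhood $O_K$ of $K$ with the following property. Let $u$ be a weak solution in $O$ with $\|u-u_0\|_{L^2(O)}\le\eps$ and with the same flux as $u_0$ through each component of $\D K$. Then $u$ is classical near $\D K$, and the rigid region of $u$ in $O_K$ is a $C^\infty$ domain diffeomorphic to $K$. For every $k$, its boundary converges to $\D K$ in $C^k$ as $\eps\to0$.
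\end{thm}

The flux condition is automatic when $\D K$ is connected.

\begin{cor}\label{CorC}
Let $\Omega_0$ be a plane channel in $\RR^2$ or $\RR^3$, or a circular pipe in $\RR^3$. Let $f=f_1e_1$ be a constant force along it, large enough to produce flow. Fix periods in the unbounded directions. There is $\eps>0$ such that, for every periodic open set $\Omega_1$ with
\[
\{x\in\Omega_0:\operatorname{dist}(x,\D\Omega_0)>\eps\}\subset\Omega_1\subset\{\operatorname{dist}(\cdot,\Omega_0)<\eps\},
\]
the periodic no-slip flow in $\Omega_1$ has an unbroken central plug with $C^\infty$ boundary. As $\eps\to0$, this boundary converges smoothly to that of the Poiseuille plug.
\end{cor}

No regularity or slow variation of the wall is assumed.

Our approach is to fix the free boundary by a change of variables adapted to the one-dimensional solution, and to differentiate the resulting degenerate equation tangentially. This is the scheme of Kinderlehrer and Nirenberg \cite{KN}, in the form used by Zahl \cite{Zahl} for Alt--Phillips problems. As in Savin's theorem \cite{Savin}, regularity comes from closeness to a smooth solution. System \eqref{problem} has no comparison principle, and the following two estimates take its place.

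The first concerns the linearized system. It is a Stokes system whose viscosity stays bounded in one direction of strain and blows up like the inverse distance to $\Gamma$ in the others. For plane Poiseuille flow, this operator appears in \cite{FHS}. We prove tame estimates for it up to $\Gamma$, counting one normal derivative as two tangential ones, as Daskalopoulos and Hamilton \cite{DH} did for the Gauss curvature flow. The estimates lose derivatives, so we improve flatness by a Nash--Moser iteration \cite{Moser} instead of rescaling. Schaeffer \cite{Sch} used such an iteration to prove stability of smooth free boundaries in the obstacle problem.

The second is a Caccioppoli inequality. In the plug the energy has linear growth, and the stress need not be close to that of $u_0$. We show that equilibrium forces it to be close on average over thin, wide boxes, and that the velocity is almost constant across the width of such boxes.

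Both theorems are perturbative and say nothing about singular points of $\Gamma(u)$. We do not know whether \eqref{nondeg} can be removed from Theorem \ref{ThmA}. It is used once, to exclude a pseudo-plug entering from the side of the ball.

Section \ref{sec:prelim} collects standard tools and fixes coordinates. Section \ref{sec:flatten} flattens the yield surface. Section \ref{sec:cacc} contains the Caccioppoli inequality, and Section \ref{sec:linear} the linear estimates. Section \ref{sec:improve} proves the improvement of flatness, and Section \ref{sec:smooth} deduces the results above.

\begin{notns}\hfill
\begin{enumerate}
\item $a\odot b=\frac12(a\otimes b+b\otimes a)$, and $\dev$ is the trace-free part. A \emph{rigid motion} is a field $R$ with $ER=0$. Adding one preserves \eqref{problem}.
\item $\TT=(\RR/4\mathbb Z)^{d-1}$. In coordinates $(y,t)\in\TT\times\RR$ we write $D_i=\D_{y_i}$. The operators $\nabla$, $\dv$, $E$ are Euclidean. Repeated indices are summed, with $i,j<d$ and $a\le d$.
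\item $\|\cdot\|$ is the $L^2$ norm, and $\|v\|_\pm=\|t^{\pm1/2}v\|$ on subsets of $\{t>0\}$.
\item $|v|_k=\max_{|\alpha|+2l\le k}\sup|D^\alpha\D_t^lv|$, taken on $\TT\times[0,1]$ unless a smaller set is specified.
\item Constants in $\lesssim$ may depend on $u_0$, $f$, $M$, the number of derivatives taken, and the exponent $m$ of Section \ref{sec:improve}. They never depend on $u,\lambda,\delta,\rho,\ell$. An exponent denoted $C$ depends only on $d$.
\end{enumerate}
\end{notns}

\section{Preliminaries}\label{sec:prelim}

We use the following facts on bounded connected Lipschitz domains; see \cite{Galdi,Temam}.
\begin{itemize}
\item Korn's inequality: $\|v\|_{H^1}\lesssim\|Ev\|+\|v\|$. The last term can be dropped if $v$ vanishes on a fixed open part of the domain or of its boundary.
\item The equation $\dv v=h$ has a solution with $\|v\|_{H^1_0}\lesssim\|h\|$ when $\int h=0$. Equivalently, Ne\v cas' inequality $\inf_c\|q-c\|\lesssim\|\nabla q\|_{H^{-1}}$ holds.
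\item $\inf_R\|v-R\|_{L^1}\lesssim\|Ev\|_{L^1}$, where $R$ ranges over rigid motions.
\end{itemize}
Our domains are cylinders of size comparable to one, under diffeomorphisms $C^2$-close to a fixed one, so the constants are uniform. We also use the \emph{absorption lemma} \cite[Lemma 6.1]{Giusti}. It states that if $Y\ge0$ is bounded and $Y(r')\le\frac12Y(r)+A(r-r')^{-p}+B$ for $r_1\le r'<r\le r_2$, then $Y(r_1)\le C_p(A(r_2-r_1)^{-p}+B)$.

Near a point or a compact component of $\Gamma(u_0)$, subtract from $u_0$ its rigid motion. On the fluid side $Eu_0=(|\sigma_0|-1)\sigma_0/|\sigma_0|$ is smooth up to $\Gamma(u_0)$. So is $u_0$, because its second derivatives are combinations of first derivatives of $Eu_0$. Let $\nu$ be the unit normal. The map $\xi\mapsto\xi\odot\nu$ is injective, so $u_0=\nabla u_0=0$ on $\Gamma(u_0)$. There $\D_\nu Eu_0=\D_\nu^2u_0\odot\nu$ is nonzero and trace free. Hence $\D_\nu^2u_0$ is a nowhere vanishing tangent field. By the Poincar\'e--Hopf theorem, a compact component of $\Gamma(u_0)$ is diffeomorphic to $\TT$ when $d\le3$.

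A \emph{chart} is a smooth embedding $x=\Psi(y,s)$ of $\TT\times[-2,2]$ with constant Jacobian, whose $s$-lines are straight. We work in one of two settings.
\begin{enumerate}
\item[(C)] $d\le3$, and $\Psi(\cdot,0)$ parametrizes a compact component of $\Gamma(u_0)$. The $s$-lines are short normal segments, parametrized so that the Jacobian is constant. We put $B_r'=\TT$ for every $r$.
\item[(L)] Near $0$, $\Gamma(u_0)$ is the graph of $g_0$, with $\nabla g_0(0)=0$ and $\D_\nu^2u_0(0)$ a positive multiple of $e_1$. We put $\Psi(y,s)=(\alpha y,g_0(\alpha y)+\beta s)$ with small constants $0<\beta\ll\alpha$, and $B_r'=\{|y|<r\}$. Outside $B_1'$ we modify $g_0$ and $f$ to make them periodic.
\end{enumerate}
In both settings we arrange that $|\sigma_0|-1$ has the sign of $s$ in $B_1'\times[-2,2]$.

Fix a smooth $\varrho\ge0$ with unit integral, supported in $\{|y|<1/4,\ 1/4<t<1/2\}$. The next lemma applies in all the coordinates $(y,t)$ of Section \ref{sec:flatten}.

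\begin{lem}\label{necas}
Let $Q^+=B_r'\times(0,r)$ with $1/2\le r\le1$, or $Q^+=\TT\times(0,1)$. Suppose that $|\int q\dv\psi|\le\int\Phi\,(|\nabla\psi|+|\psi|)$ for all $\psi\in C_c^\infty(Q^+)$. Then $\|q-\int q\varrho\|_+\lesssim\|\Phi\|_+$.
\end{lem}
\begin{proof}
Apply Ne\v cas' inequality on $Q^+\cap\{t>h\}$, square it, and integrate over $0<h<1/8$.
\end{proof}

\section{Flattening the Yield Surface}\label{sec:flatten}

A \emph{profile} is a triple $\pp=(g,V,P)$ of smooth functions, where $g:\TT\to\RR$ and $(V,P):\TT\times[0,1]\to\RR^{d-1}\times\RR$. It defines coordinates $x=\Psi(y,t+g(y))$, that is, $t=s-g(y)$. Put
\[
X_i=D_ix,\qquad X_d=\D_tx,\qquad n^i=\nabla y_i,\qquad n=\nabla t .
\]
Since the Jacobian is constant, for vector fields and symmetric tensors we have
\begin{equation}\label{div}
\dv(v^aX_a)=D_iv^i+\D_tv^d,\qquad \dv\tau=D_i(\tau n^i)+\D_t(\tau n).
\end{equation}
We write
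\[
\Omega=\TT\times(0,1),\qquad Q_r=Q_r(\pp)=B_r'\times(-r,r),\qquad Q_r^+=Q_r\cap\{t>0\},
\]
all in the coordinates $(y,t)$. The velocity of the profile is $U=0$ for $t\le0$ and
\begin{equation}\label{U}
U=t^2V_iX_i-\Big(\int_0^t\varsigma^2D_iV_i(y,\varsigma)\,d\varsigma\Big)X_d\qquad\text{for }t>0 .
\end{equation}
It is divergence free. The tensor $EU/t$ is smooth on $\overline\Omega$ and equals $2\xi_1\odot n$ on $\{t=0\}$, where $\xi_1=V_i(y,0)X_i$.

By Section \ref{sec:prelim}, $u_0$ is the velocity of a profile $\pp_0$ with $g=0$ and $P=-\frac1d\tr T_0$. In case (L) this holds over $B_1'$. There we extend $\pp_0$ to $\TT$ keeping $V_1(y,0)>0$, and we take $\beta$ so small that $EU/t\neq0$ on $\overline\Omega$.

We only consider profiles with $|\pp-\pp_0|_{20}\le c_0$, where $c_0$ is small. On $\overline\Omega$ we may then write $EU=tbN$ with $|N|=1$ and $b$ bounded below. We define the stress and the \emph{residual} of $\pp$ by
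\[
\Theta=EU+N-PI,\qquad F=\dv\Theta+f\qquad(t\ge0).
\]
Complete $V(y,0)$ to a smooth basis of $\RR^{d-1}$ by fields independent of $\pp$. This is possible in (C) because $d\le3$, and in (L) because $V_1>0$. We obtain a basis $\xi_1,\dots,\xi_{d-1}$ of $n^\perp$. Let $J$ be the matrix with columns $\xi_1,\dots,\xi_{d-1},n$.

Next we extend $\Theta=\Theta^{aa'}X_a\otimes X_{a'}$ to $-1\le t<0$. Let $\mathfrak E$ be Seeley's extension operator in $t$ \cite{Seeley}, which commutes with $D$ and is bounded on every $C^k$. Let $T_0^{ij}$ be the components of $T_0$ in the chart. In case (L), extend them smoothly outside $B_1'$. Set
\[
\Theta^{ij}=T_0^{ij}+\mathfrak E(\Theta^{ij}-T_0^{ij})\qquad(i,j<d).
\]
Because $\D_tX_d$ is parallel to $X_d$, the equation $\dv\Theta+f=0$ is a linear system of ordinary differential equations in $t$, first for $\Theta^{dj}$ and then for $\Theta^{dd}$. We solve it with $\Theta n$ continuous at $t=0$. For $t<0$ we put $N=\dev\Theta$ and $F=0$. Then $\Theta$ is Lipschitz, and on both sides
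\[
\Sigma:=\dev\Theta=EU+N,\qquad \dv\Theta+f=F .
\]
For $\pp=\pp_0$ we recover $T_0$ over $B_1'$. If $F=0$ over $B_r'$, then $\Theta$ is smooth across $t=0$ there, since it solves the same differential equations on both sides.

\begin{lem}\label{subyield}
There are $c,h_0>0$ such that, if $c_0$ is small and $|F(y,0^+)|\le c_0$, then $|N(y,t)|\le1-c|t|$ for $-4h_0\le t\le0$.
\end{lem}
\begin{proof}
The components $\D_t\Theta^{ij}$ do not jump at $t=0$. By \eqref{div}, $\D_t(\Theta n)$ jumps by $F(y,0^+)$. For $t>0$ we have $|\Sigma|=1+tb$. Taylor's formula gives $|N|\le1-|t|b(y,0)+O(c_0|t|+t^2)$ for $t<0$.
\end{proof}

We fix any such $h_0\le1/32$ and take $c_0\le h_0$. Both main theorems follow from the next one.

\begin{thm}\label{core}
Let $u\in H^1(\Psi(B_1'\times(-1,1)))$ vanish for $s\le-2h_0$. In case (C), assume that $u$ is a weak solution in $\{-2h_0<s<1\}$. In case (L), assume that it is a weak solution in the whole cylinder and is the restriction of an $M$-nondegenerate one. For every $k$ and $\eps'>0$ there is $\eps>0$ such that, if $\|u-u_0\|\le\eps$, then some profile satisfies
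\[
|\pp-\pp_0|_k\le\eps',\qquad u=U\ \text{ and }\ F=0\ \text{ in }Q_{1/2}(\pp).
\]
\end{thm}

Until the end of its proof, $u$ is as in Theorem \ref{core}.

We need smoothing operators $\cS_\lambda$, $\lambda\ge1$. Extend in $t$ across $t=0$ and $t=1$. Then convolve with a Schwartz kernel whose higher moments vanish, at scale $\lambda^{-1}$ in $y$ and $\lambda^{-2}$ in $t$. Functions of $y$ alone are smoothed only in $y$. This gives
\begin{equation}\label{smoothing}
|\cS_\lambda h|_k\le A_k\lambda^k|h|_0,\qquad |h-\cS_\lambda h|_l\lesssim\lambda^{-2k}|h|_{l+2k}.
\end{equation}
A profile is \emph{$\lambda$-admissible} if
\[
|\pp-\pp_0|_k\le c_1A_k\lambda^{(k-20)_+}\quad\text{for all }k,\qquad\text{where }c_1=c_0/(2A_{20}).
\]
A function $c$ is \emph{tame} if $|c|_k\lesssim\lambda^{(k-1)_+}$ for all $k$. Each coefficient below is obtained from $\pp$ by smooth operations, averages in $t$, and fewer than $20$ weighted derivatives. Here division by $t$ of a function vanishing at $t=0$ counts as one derivative $\D_t$. So for an admissible profile all these coefficients are tame, including $J$, $N$, $b$ and $F$.

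\section{Caccioppoli Inequality}\label{sec:cacc}

Given a profile, put
\[
w=u-U,\qquad S=T-\Theta=\sigma-\Sigma-qI,\qquad \mu=1-N:Z .
\]
We normalize the pressure by $\int q\varrho=0$. Then $\dv S=-F$, and $w=0$ for $s\le-2h_0$. Define
\[
e=(\sigma-\Sigma):Ew=|Ew|^2+(|Eu|+|EU|)\mu,\qquad
\cD(\pp,r)=\Big(\int_{Q_r}|e|\Big)^{1/2}+\sup_{Q_r^+}|F| .
\]
The \emph{excess} $\cD$ is our measure of flatness. We always take $r\ge1/2$. Note that
\begin{equation}\label{mu}
2\mu=|Z-N|^2+(1-|Z|^2)+(1-|N|^2).
\end{equation}
Suppose $\cD(\pp,r)\le\delta\le c_0$. By Lemma \ref{subyield}, in $Q_r\cap\{t\ge-4h_0\}$ we have $2\mu\ge|Z-N|^2$ and $\mu\ge ct_-$. Korn's inequality and Lemma \ref{necas} then give, on $Q_r$,
\begin{equation}\label{basic}
\|w\|_{H^1}+\|S\|_++\|Z-N\|_+\lesssim\delta,\qquad \int_{t<0}|t||Ew|\lesssim\delta^2,\qquad\int_{t<0}|Ew|\lesssim\delta^{4/3}.
\end{equation}
The last bound follows by splitting the integral at $t=-\delta^{2/3}$. In case (L), Ne\v cas' inequality also gives $\|S\|_{L^2(Q_r)}\lesssim1$.

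A \emph{cutoff} will be a smooth $\chi$ with $0\le\chi\le1$ that vanishes near the top and the side of $Q_r$, and is independent of $t$ for $t\le1/4$. In case (C) it is also independent of $y$. Testing $\dv S=-F$ with $\chi w$ gives
\begin{equation}\label{energy}
\int\chi e=\int\chi F\cdot w-\int S:(w\odot\nabla\chi).
\end{equation}

\begin{lem}\label{compare}
If $\cD(\pp,r)\le\delta\le c_0$ and $|\pp'-\pp|_{20}\le\delta$, then $\int_{Q_{r-\delta}(\pp')}|e'|\lesssim\delta^2$.
\end{lem}
\begin{proof}
Only $t\ge-4h_0$ matters. At a fixed point $x$ we have $|N'-N|+|EU'-EU|+|t'-t|\lesssim\delta$. Also $|1-|N'|^2|\lesssim t'_-\lesssim\mu+\delta\mathbf 1_{|t|\le\delta}$. By \eqref{mu},
\[
|\mu'|\lesssim\mu+\delta^2+\delta\mathbf 1_{|t|\le\delta},\qquad|EU'|\lesssim|EU|+\delta\mathbf 1_{|t|\le\delta}.
\]
Hence $|e'|\lesssim e+\delta^2(1+|Eu|)+\delta(1+|Eu|)\mathbf 1_{|t|\le\delta}$. On $\{|t|\le\delta\}$ we have $\delta|Eu|\lesssim|Ew|^2+\delta^2$. Integrating gives the claim.
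\end{proof}

The following lemma controls the part of \eqref{energy} that lies in the plug. In case (C) this part vanishes.

\begin{lem}\label{flux}
Assume (L), and let $\rho$ be small. Suppose that $\cD(\pp,r)\le\delta$ and that $w=0$ in $Q_r\cap\{t<-\ell\}$, where $\delta\le\ell\le\rho^2$. Let $\chi=\chi(y)$ be supported in $B'_{r-\rho}$, with $|D^k\chi|\lesssim\rho^{-k}$. Then
\[
\Big|\int_{t<0}S:(w\odot\nabla\chi)\Big|\lesssim\big(\rho^{-1}\log(1/\delta)\big)^C\ell^{1/8}\delta^2 .
\]
\end{lem}
\begin{proof}
In this proof, $\la$ hides a factor $(\rho^{-1}\log(1/\delta))^C$. In case (L), the vectors $n^i$ are constant, and $X_i$, $n$, $\xi_1$ depend only on $y$. Fix $i$ and put $W=wD_i\chi$. We must estimate $\int_{t<0}Sn^i\cdot W$. Integrating $\D_tw$ from $t=-\ell$ gives
\begin{equation}\label{sliceL2}
\|W(\cdot,t)\|_{L^2(dy)}\la\ell^{1/2}\delta\qquad(t\le0).
\end{equation}
So the region $-2\delta^3<t<0$ contributes $\la\delta^{5/2}$. The rest is covered by $O(\log(1/\delta))$ layers $L_h=\{-2h<t<-h\}$ with $\delta^3\le h\le\ell$. Fix such a layer and put $\kappa=h^{3/4}\ll\rho$. A subscript $\kappa$ denotes convolution in $y$ with an even, nonnegative mollifier of radius $\kappa$. We write $v^*$ for the average of $|v|$ over the $y$-ball of that radius.

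\smallskip
\emph{Step 1: on $B'_{r-\rho/2}\times(-1/4,1/4)$ we have}
\begin{equation}\label{trunc}
|S|\la1+R_0,\qquad\text{\emph{where} }\|R_0\|\lesssim\delta .
\end{equation}
In $Q_r$ we have $\Delta q=\dv\dv(Z-N)+\dv\dv Ew+\dv F$. Extend the three data by zero and take potentials. Then $q=q_1+q_2+q_3$, where $q_1$ comes from $Z-N$, $\|q_2\|_{L^2(Q_r)}\lesssim\delta$, and $q_3$ is harmonic.

The Calder\'on--Zygmund inequality \cite{Stein} gives $\|q_1\|_{L^p}\lesssim p$ for $p\ge2$. So $\int_{Q_r}e^{c'|q_1|}\lesssim1$ for some $c'>0$. Consequently $|q_1|$ exceeds a fixed multiple of $\log(1/\delta)$ only by a function of $L^2$ norm $\lesssim\delta$. Finally $\|q_3\|\lesssim1$, so $|q_3|\lesssim\rho^{-d/2}$ on the stated set. This proves \eqref{trunc}.

\smallskip
\emph{Step 2: the velocity satisfies}
\begin{equation}\label{vel}
\|W\|_{L^1(L_h)}\la\delta^2,\qquad\|W-W_\kappa\|_{L^1(L_h)}\la h^{1/4}\delta^2 .
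\end{equation}
Take $d$ independent constant vectors $\xi$ close to $e_d$. Integrate $\D_\xi(w\cdot\xi)=\xi\cdot Ew\,\xi$ along lines, starting from $\{t=-\ell\}$. By \eqref{basic},
\[
\|W(\cdot,-h)\|_{L^1(dy)}\la\int_{t<-h}|Ew|\lesssim\delta^2/h .
\]
This holds at every depth. It gives the first bound in \eqref{vel}, and also $\int_{t<-h}|W|\la\delta^2$.

Let $N_0=N(y,0)$, and let $\Pi_0$ be the projection orthogonal to $N_0$. For $t<0$ we have $Ew=|Ew|Z$, so $|\Pi_0Ew|\lesssim|Ew|(\mu^{1/2}+|t|)$. Since $\int_{t<0}|Ew|\mu\le\delta^2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{transv}
\int_{t<-h}|\Pi_0EW|+|W|\la h^{-1/2}\delta^2 .
\end{equation}
Now $N_0$ is parallel to $\xi_1\odot n$, so it is orthogonal to $n\otimes n$ and to every $X_j\odot X_l$ with $j,l<d$. With $\omega_j=W\cdot X_j$, it follows that
\[
|n\cdot\nabla(W\cdot n)|+|D_j\omega_l+D_l\omega_j|\lesssim|\Pi_0EW|+|W| .
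\]
Apply the divergence theorem to $|W\cdot n|\,n$ below each slice of $L_h$. By \eqref{transv}, this gives $\|W\cdot n\|_{L^1(L_h)}\la h^{1/2}\delta^2$.

On each slice, let $E'$ be the symmetric gradient in $y$. The identity $\Delta_y\omega=2\dv_yE'\omega-D\tr E'\omega$ represents $\omega$ as the convolution of $E'\omega$ with a kernel on $\RR^{d-1}$. This kernel is homogeneous of degree $2-d$ and smooth away from $0$. Therefore
\[
\|\omega-\omega_\kappa\|_{L^1(L_h)}\lesssim\kappa\log(1/\kappa)\|E'\omega\|_{L^1(L_h)}\la h^{1/4}\delta^2 .
\]
The field $W$ is recovered from $(\omega,W\cdot n)$ by a Lipschitz matrix. This proves \eqref{vel}.

\smallskip
\emph{Step 3: on $L_h$, over the support of $\chi$, we have}
\begin{equation}\label{avgS}
|S_\kappa|\la\ell^{1/8}+\ell^{-1/8}R_1,\qquad\text{\emph{where} }\|R_1\|_{L^2(L_h)}\lesssim h^{-1/2}\delta .
\end{equation}
Let $Y=(Sn)_\kappa$. By \eqref{div}, $|\D_tY|\lesssim S^*/\kappa+\delta$. Comparing with the fluid layer $h<t<2h$, we get on $L_h$
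\[
|Y|\lesssim\frac1h\int_h^{2h}S^*\,dt+\frac1\kappa\int_{-2h}^{2h}S^*\,dt+h\delta\la h^{1/4}+R_2(y),\qquad\|R_2\|_{L^2(dy)}\lesssim\delta/h .
\]
Here we used $\|S\|_+\lesssim\delta$ for the first integral and \eqref{trunc} for the second.

Next, $N_0:S=\xi_1\cdot Sn/|\xi_1\odot n|$, and $\mu=-N_0:S+N_0:Ew+O(h)$. Hence
\[
\mu_\kappa\lesssim|Y|+\kappa S^*+(Ew)^*+h .
\]
Also $|Z-N|\le\ell^{1/8}+\ell^{-1/8}\mu$, and $q|n|^2=n\cdot(\sigma-\Sigma)n-n\cdot Sn$. Together these give
\[
|S_\kappa|\lesssim\ell^{1/8}+\ell^{-1/8}\big(|Y|+\kappa S^*+(Ew)^*+h\big).
\]
Since $h\le\ell$, \eqref{avgS} follows.

\smallskip
To conclude, write $\int_{L_h}Sn^i\cdot W=\int_{L_h}Sn^i\cdot(W-W_\kappa)+\int_{L_h}S_\kappa n^i\cdot W$. By \eqref{sliceL2}, $\|W\|_{L^2(L_h)}\la(h\ell)^{1/2}\delta$. By \eqref{trunc} and \eqref{vel}, the first integral is $\la(h^{1/4}+\ell)\delta^2$. By \eqref{vel} and \eqref{avgS}, the second is $\la(\ell^{1/8}+\ell^{3/8})\delta^2$. Summing over the layers finishes the proof.
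\end{proof}

\section{Analysis of the Linearized System}\label{sec:linear}

Let $\pp$ be $\lambda$-admissible, and put $\rho=\lambda^{-1/4}$. Let $\Pi$ be the projection of symmetric matrices orthogonal to $N$. The derivative of $\xi\mapsto\xi+\xi/|\xi|$ at $EU$ is the symmetric operator
\[
A=\operatorname{Id}+\frac{\Pi}{tb}.
\]
For $G\in C^\infty(\overline\Omega)$ and symmetric $H\in C_c^\infty(\Omega)$, consider
\begin{equation}\label{lin}
\begin{cases}
\tau=A(Ev-H)-\pi I,\quad \tr(Ev-H)=0,\quad \dv\tau=-G&\text{in }\Omega,\\
v=0\ \text{ on }\{t=0\},\qquad\tau n=0\ \text{ on }\{t=1\}.
\end{cases}
\end{equation}

\begin{prop}\label{linear}
Problem \eqref{lin} has a solution with $v,\pi,\tau\in C^\infty(\overline\Omega)$ and
\[
\|v\|_{H^1}+\|\tau\|_+\lesssim a_0:=\|G\|_++\|H\|_- .
\]
For every $k$ there is $k'=k'(k,d)$ with the following property. Suppose that $a\ge a_0$, and that on $Q_r^+$ we have $H=0$ and $|G|_l\le a\lambda^l$ for $l\le k'$. Then
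\begin{equation}\label{tame}
|v|_k+|\pi|_k+|\tau|_k\lesssim a\lambda^{k+C}\qquad\text{on }Q^+_{r-\rho},
\end{equation}
provided $r-\rho\ge1/2$. The same holds with both cylinders replaced by $\Omega$.
\end{prop}

\begin{proof}
Write $v=Jz$, $\cE z=E(Jz)$, $\cP z=\Pi\cE z$, and
\[
\Lambda z=(t\D_tz_1,\ \D_tz_2,\dots,\D_tz_d,\ Dz,\ z).
\]
At $t=0$, $\Pi(\xi\odot n)=0$ exactly when $\xi$ is parallel to $\xi_1$. Therefore $\cP z$ is a linear function of $\Lambda z$ with tame coefficients. Conversely,
\begin{equation}\label{conv}
|\Lambda z|\lesssim|\cP z|+t|\nabla z|+|Dz|+|z| .
\end{equation}
Put $\theta=\tau-(Ev-H)$. Since $\Pi I=I$, problem \eqref{lin} reads
\begin{equation}\label{weak}
\int(\cE z-H):\cE\psi+\theta:\cP\psi=\int G\cdot J\psi,\qquad \cP z-\Pi H=tb\dev\theta,\qquad \Pi\theta=\theta .
\end{equation}
Here $\psi$ ranges over
\[
\mathcal H=\{\psi\in H^1(\Omega):\ \psi|_{t=0}=0,\ \|\Lambda\psi\|_-<\infty\}.
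\]
In Steps 1 and 2 we assume that all tangential derivatives of $(z,\theta)$ lie in $\mathcal H\times L^2(t\,dx)$.

\smallskip
\emph{Step 1: energy estimate.} Taking $\psi=z$ gives
\[
\|\cE z\|^2+\|\dev\theta\|_+^2\lesssim\|H\|^2+\|\theta\|_+\|H\|_-+\|G\|_+\|z\|_- .
\]
The test field $J\psi=X_d\int_0^t\varrho$ has divergence $\varrho$, so it controls $\int\pi\varrho$. Lemma \ref{necas} then bounds $\|\pi\|_+$ by $\|\cE z\|+\|\dev\theta\|_++a_0$. By the inequalities of Korn and Hardy,
\[
\|z\|_{H^1}+\|\cP z\|_-+\|\theta\|_+\lesssim a_0 .
\]

\smallskip
\emph{Step 2: tangential derivatives.} Let $k\ge1$, and assume that $\|D^\alpha G\|_++\|D^\alpha H\|_-\lesssim a\lambda^{|\alpha|}$ on $Q_r^+$ for $|\alpha|\le k$. With norms taken on $Q_r^+$, define
\[
Y_k(r)=\max_{|\alpha|\le k}\lambda^{-|\alpha|}\big(\|D^\alpha z\|_{H^1}+\|\cP D^\alpha z\|_-+\|D^\alpha\theta\|_+\big).
\]
Write $Y_k=Y_k(r)$ and $W=(Y_kY_{k-1})^{1/2}$. For $|\beta|<k$, Hardy's inequality gives
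\[
\|DD^\beta z\|_-^2\le\|DD^\beta z/t\|\,\|DD^\beta z\|\lesssim\lambda^{2|\beta|+1}W^2 .
\]
With \eqref{conv} we obtain
\begin{equation}\label{half}
\|\Lambda D^\beta z\|_-\lesssim\lambda^{|\beta|+1/2}W\qquad(|\beta|<k).
\end{equation}
This gain of half a derivative is what closes the estimate.

Fix $|\alpha|=k$ and $r'<r$, and put $L=1+\lambda^{-1/2}/(r-r')$. Let $\zeta$ be a cutoff between $Q_{r'}$ and $Q_r$ with $|\nabla^l\zeta|\lesssim(L\lambda^{1/2})^l$. Put $\psi=\zeta^2D^\alpha z$, and test \eqref{weak} with $(-1)^kD^\alpha\psi$. A superscript $\gamma$ on an operator means that $D^\gamma$ is applied to its coefficients, which then have size $\lesssim\lambda^{|\gamma|-1}$. We get
\begin{multline}\label{leibniz}
\int D^\alpha(\cE z-H):\cE\psi+D^\alpha\theta:\cP\psi=\int D^\alpha(J^TG)\cdot\psi\\
-\sum_{0\ne\gamma\le\alpha}\binom\alpha\gamma\int D^{\alpha-\gamma}(\cE z-H):\cE^\gamma\psi+D^{\alpha-\gamma}\theta:\cP^\gamma\psi .
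\end{multline}
Put $\mathcal R=L^2\lambda^{2k}(Y_k+a)(W+a)$. Differentiating the second relation in \eqref{weak} and using \eqref{half}, we find
\begin{equation}\label{diffconst}
\|\cP D^\alpha z-tb\dev D^\alpha\theta\|_-+\|D^\alpha(\cE z-H)-\cE D^\alpha z\|\lesssim\lambda^k(W+a).
\end{equation}
By \eqref{half} we also have $\|\,|\nabla\zeta|D^\alpha z\|_-\lesssim L\lambda^kW$. So the left side of \eqref{leibniz} equals
\[
\|\zeta\cE D^\alpha z\|^2+\int\zeta^2tb\,|\dev D^\alpha\theta|^2+O(\mathcal R).
\]

On the right side, the term with $G$ and the terms with $\cE^\gamma$ are $O(\mathcal R)$ by the Cauchy--Schwarz inequality. For the terms with $\cP^\gamma$, write $D^\alpha=D_iD^\beta$ and
\[
\psi=D_i(\zeta^2D^\beta z)-(D_i\zeta^2)D^\beta z .
\]
Recall that $\cP^\gamma=c^\gamma\Lambda$, where $c^\gamma$ denotes $D^\gamma$ of a tame coefficient, and that $\Lambda$ commutes with $D_i$. After an integration by parts, the first piece is at most
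\[
\|D_i(c^\gamma D^{\alpha-\gamma}\theta)\|_+\,\|\Lambda(\zeta^2D^\beta z)\|_-\lesssim\lambda^kY_k\cdot L\lambda^{k-1/2}W .
\]
The second piece is $\lesssim\lambda^{k-1}Y_k\cdot L^2\lambda^kW$. Both are $O(\mathcal R)$.

By Korn's inequality and \eqref{diffconst}, the norms $\|D^\alpha z\|_{H^1}$, $\|\cP D^\alpha z\|_-$ and $\|\dev D^\alpha\theta\|_+$ on $Q_{r'}^+$ are $\lesssim\mathcal R^{1/2}$. For the pressure, apply $D^\alpha$ to $\dv\tau=-G$, written in the form \eqref{div}. The commutator is the divergence of a tensor whose $\|\cdot\|_+$ norm is $\lesssim\lambda^k(Y_{k-1}+a)$. Moreover $|\int\varrho D^\alpha\pi|\lesssim Y_0$ by integration by parts. Lemma \ref{necas} now gives the same bound for $\|D^\alpha\pi\|_+$. Hence
\[
Y_k(r')\lesssim L(Y_k+a)^{3/4}(Y_{k-1}+a)^{1/4}.
\]
By Young's inequality and the absorption lemma, $Y_k(r-\lambda^{-1/2})\lesssim Y_{k-1}(r)+a$. The same holds with $\rho/k_1$ in place of $\lambda^{-1/2}$, for any fixed $k_1$. By induction and Step 1,
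\begin{equation}\label{tang}
Y_k(r-\rho)\lesssim a .
\end{equation}
On $\Omega$ we take $\zeta=1$ and obtain the same bound.

\smallskip
\emph{Step 3: existence.} We use elliptic regularization \cite{KoN}. Add $\iota\int\Lambda z\cdot\Lambda\psi/t$, with $0<\iota\le1$, to the left side of \eqref{weak}. The resulting form is coercive on $\mathcal H$. Lemma \ref{necas} and the test field of Step 1 give the inf-sup condition for the divergence on $\mathcal H\times L^2(t\,dx)$. So the regularized problem defines an isomorphism of this space onto its dual.

The space is invariant under translations in $y$. The translated coefficients and data depend smoothly on the translation, and therefore so does the translated solution. Thus all its tangential derivatives lie in the same space. Steps 1 and 2 apply on $\Omega$, with $\sqrt\iota\,\|\Lambda D^\alpha z\|_-$ included in $Y_k$, and with constants independent of $\iota$. Indeed, the new term commutes with $D$ and has the good sign. In the pressure estimate it only adds $\iota\|\Lambda D^\alpha z\|_-$ and terms of lower order. Letting $\iota\to0$ gives a solution of \eqref{weak}. All its tangential derivatives lie in $\mathcal H\times L^2(t\,dx)$, by \eqref{half}.

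\smallskip
\emph{Step 4: normal derivatives.} Put $\omega=\tau n$ and $\Upsilon=D_iv\odot n^i-H$, so that $Ev-H=\D_tv\odot n+\Upsilon$. We claim that
\begin{equation}\label{ode}
\D_tv=a_1\omega+a_2\Upsilon,\qquad\tau=a_3\omega+a_4\Upsilon/t,\qquad\D_t\omega=-G-D_i(\tau n^i),
\end{equation}
with tame coefficients $a_1,\dots,a_4$. The last equation is \eqref{div}.

Incompressibility gives $n\cdot\D_tv=-\tr\Upsilon$. The other components of $\D_tv$ solve
\[
A(\D_tv\odot n+\Upsilon):(\xi_j\odot n)=\omega\cdot\xi_j,\qquad 1\le j<d .
\]
The equation with $j=1$ has smooth coefficients, because $\Pi(\xi_1\odot n)=O(t)$. Multiply the other equations by $t$. In the basis $(\xi_j)$, the matrix of this system is then smooth, and it is invertible for $t>0$. At $t=0$ it is block triangular with positive definite diagonal blocks. This gives the first formula in \eqref{ode}.

If $\Upsilon=0$, then at $t=0$ the equations with $j\ge2$ force $\D_tv$ to be parallel to $\xi_1$. Hence $A(a_1\omega\odot n)$ has smooth coefficients. Finally, $\pi$ is determined by $n\cdot\omega$. This gives the second formula.

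Now work on $Q^+_{r-\rho}$, where $H=0$. We show by induction on $l$ that, for all $\alpha$,
\begin{equation}\label{normal}
\|D^\alpha\D_t^l\omega\|+\|D^\alpha\D_t^{l+1}v\|\lesssim a\lambda^{|\alpha|+2l+1}.
\end{equation}
For $l=0$, use \eqref{tang}, the last equation in \eqref{ode}, and $\|\omega\|\lesssim\|\omega\|_++\|\D_t\omega\|_+$.

For the inductive step, note that $v/t=\int_0^1\D_tv(y,\varsigma t)\,d\varsigma$. Hence $\|D^\alpha\D_t^l(v/t)\|\lesssim\|D^\alpha\D_t^{l+1}v\|$. The second equation in \eqref{ode} then gives $\|D^\alpha\D_t^l\tau\|\lesssim a\lambda^{|\alpha|+2l+2}$. The third equation gives \eqref{normal} for $\D_t^{l+1}\omega$, and the first gives it for $\D_t^{l+2}v$.

Sobolev embedding and $\pi=-\frac1d\tr\tau$ now yield \eqref{tame}. Each order uses finitely many derivatives of $G$. Since $H/t$ is smooth, the same induction on $\Omega$ shows that the solution is smooth on $\overline\Omega$.
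\end{proof}

\section{Improvement of Flatness}\label{sec:improve}

\begin{prop}\label{improve}
There are $\vartheta\in(0,1/2)$ and $m_*$, depending only on $d$ and $M$, such that the following holds for every integer $m\ge m_*$ and every $\lambda\ge\lambda_*(m)$. Put $\lambda'=\lambda^{1+\vartheta}$ and $\rho=\lambda^{-1/4}$. Let $\pp$ be $\lambda$-admissible and $5/8\le r\le3/4$, and suppose that
\[
\cD(\pp,r)\le\delta:=\lambda^{-m}.
\]
Then there is $\hh$ with $|\hh|_0\le(\lambda')^{-m/2}$ such that $\pp'=\pp+\cS_{\lambda'}\hh$ satisfies
\[
\cD(\pp',r-8\rho)\le(\lambda')^{-m-1}.
\]
\end{prop}

\begin{proof}
Here $\la$ hides a factor $\lambda^C$, with $C$ independent of $m$. For large $\lambda$, this absorbs powers of $\rho^{-1}$ and of $\log(1/\delta)$.

\smallskip
\emph{Step 1: the linear solution.} Let $\chi$ be a cutoff between $Q_{r-\rho}$ and $Q_r$. By \eqref{basic}, every slice of $w$ has $L^2$ norm $\lesssim\delta$. So
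\[
\|(w\odot\nabla\chi)\mathbf 1_{t>\delta}\|_-\la\delta,\qquad\int_{0<t<\delta}|w||\nabla\chi|\la\delta^{3/2}.
\]
By mollification we can choose smooth $H$ and $G$ as in \eqref{lin}, with $H=0$ and $G=F$ on $Q^+_{r-2\rho}$, such that
\begin{equation}\label{data}
\|H\|_-+\|G\|_+\la\delta,\qquad\|H-w\odot\nabla\chi\|_{L^1(\Omega)}+\|G-\chi F+S\nabla\chi\|_+\la\delta^{3/2}.
\end{equation}
On $Q_r^+$ we have $|F|\le\delta$ and $|F|_l\lesssim\lambda^l$ for every $l$. Interpolation in the variables $(\lambda y,\lambda^2t)$ gives $|F|_k\lesssim\delta^{1-1/m}\lambda^k=\delta\lambda^{k+1}$. Let $(v,\pi,\tau)$ be the solution given by Proposition \ref{linear}. Then
\begin{equation}\label{vbound}
\|v\|_{H^1(\Omega)}\la\delta,\qquad|v|_k+|\pi|_k\la\delta\lambda^k\ \text{ on }Q^+_{r-3\rho}\text{ for every }k .
\end{equation}

\smallskip
\emph{Step 2: there is $\eta=\eta(d)\in(0,1/5)$ such that}
\begin{equation}\label{close}
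\|\chi w-v\|_{L^2(\Omega)}\la\delta^{1+\eta}.
\end{equation}
We argue by duality. Let $\widehat G$ be smooth with $\|\widehat G\|_{C^{k_1}}\le1$, where $k_1=k_1(d)$ is large. Let $\psi$, with stress $\widehat\tau$, solve \eqref{lin} with data $(\widehat G,0)$. Then $\|\psi\|_{C^2}+\|\widehat\tau\|_{C^2}\la1$. In particular $|AE\psi|\la1$. Integrating by parts, with $\nu=n/|n|$, gives
\begin{align}
\int_\Omega v\cdot\widehat G&=\int_\Omega G\cdot\psi+\widehat\tau:H,\label{dual1}\\
\int_\Omega\chi w\cdot\widehat G&=\int_\Omega\chi Ew:AE\psi+\widehat\tau:(w\odot\nabla\chi)+\int_{t=0}\chi w\cdot\widehat\tau\nu .\label{dual2}
\end{align}

For the boundary term, extend the traction $\chi\widehat\tau\nu$ to a divergence-free symmetric tensor on $\{t<0\}$. To do so, solve the differential equations of Section \ref{sec:flatten} with zero tangential block and zero force. The extension is $\la1$ and is supported over $B_r'$. So the boundary term is $\la\int_{t<0}|Ew|\lesssim\delta^{4/3}$.

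In $\{t>0\}$, write $\sigma-\Sigma=AEw+\Xi$. Then
\[
|\Xi|\lesssim|Ew|^2/t^2 .
\]
Indeed, this is Taylor's formula where $|Ew|\le|EU|/2$. Elsewhere it follows from $|\Xi|\le2+|Ew|/|EU|$.

Put $h=\delta^{2/5}$, and shift $\psi=\psi^aX_a$ away from the boundary:
\[
\psi_h=\psi^a(y,t-h)\,X_a(y,t)\,\mathbf 1_{t>h}.
\]
This field is Lipschitz and divergence free. It satisfies $|\psi-\psi_h|\la\min(h,t)$, and $|E\psi-E\psi_h|\la h$ for $t>h$. Testing $\dv S=-F$ with $\chi\psi_h$ gives
\[
\int\chi(\sigma-\Sigma):E\psi_h=\int(\chi F-S\nabla\chi)\cdot\psi_h .
\]
By \eqref{basic} and \eqref{data}, the right side differs from $\int G\cdot\psi$ by $\la\delta h^{1/2}$. The left side differs from $\int\chi Ew:AE\psi$ by at most
\[
\int_{0<t<h}\chi|Ew||AE\psi|+\int_{t>h}\chi\big(|AEw||E\psi-E\psi_h|+|\Xi||E\psi_h|\big)\la\delta h^{1/2}+\frac{\delta^2}{h^2}.
\]
Subtracting \eqref{dual1} from \eqref{dual2}, we conclude that $\phi=\chi w-v$ satisfies
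\[
\Big|\int_\Omega\phi\cdot\widehat G\Big|\la\delta^{6/5}\|\widehat G\|_{C^{k_1}}\qquad\text{for all smooth }\widehat G .
\]
Take for $\widehat G$ the mollification, at scale $\delta^\eta$, of the even reflection of $\phi$. Since $\|\phi\|_{H^1}\la\delta$, we get
\[
\|\phi\|\la\delta^{6/5-\eta(k_1+d/2)}+\delta^{1+\eta}.
\]
This is \eqref{close}, with $\eta(k_1+d/2+1)=1/5$.

\smallskip
\emph{Step 3: the new profile.} Since $\tau$ is smooth, $\Pi Ev=0$ on $\{t=0\}$. There $Ev=\D_tv\odot n$. So $\D_tv=-2\varphi\,\xi_1$ on $\{t=0\}$ for a smooth function $\varphi(y)$, which is the displacement of the yield surface. Define
\[
\dot V_i=t^{-2}\big(n^i\cdot v+\varphi\,\D_t(t^2V_i)\big),\qquad\dot P=\pi+\varphi\,\D_tP .
\]
The choice of $\varphi$ makes $\dot V$ smooth. Multiply $\varphi,\dot V,\dot P$ by smooth functions that equal $1$ on $Q^+_{r-4\rho}$ and vanish outside $Q^+_{r-3\rho}$, using a function of $y$ alone for $\varphi$. Call the result $\hh$. By \eqref{vbound}, $|\hh|_k\la\delta\lambda^k$ for all $k$. For large $m_*$ this gives $|\hh|_0\le(\lambda')^{-m/2}$. By \eqref{smoothing}, with $k$ large depending on $m$ and $\vartheta$,
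\begin{equation}\label{serr}
|\hh-\cS_{\lambda'}\hh|_{20}\la\delta\lambda^{-2\vartheta k}\le\delta^2,\qquad\text{and so}\qquad|\pp'-\pp|_{20}\la\delta .
\end{equation}

Differentiate the profile in the direction $\hh$, at a fixed point $x\in Q^+_{r-4\rho}$. The derivative of $t$ is $-\varphi$. So the derivative of the pressure is $\pi$, and the derivative of $n^i\cdot U=t^2V_i$ is $n^i\cdot v$. The derivative of $U$ therefore differs from $v$ by a divergence-free multiple of $X_d$ that vanishes at $t=0$. By \eqref{div}, it equals $v$.

It follows that the derivative of $\Theta$ is $\tau$, and that of $F$ is $\dv\tau=-F$. At fixed $(y,t)$, the derivative of $F$ is $-F+\varphi\D_tF$, and $|\varphi\D_tF|\la\delta^2$.

Now $F(y,t)$ is a smooth function of $\pp$ in the norm $|\cdot|_{20}$. By \eqref{U}, $U(x)$ is a $C^{1,1}$ function of $\pp$. Taylor's formula and \eqref{serr} give, in $Q_{r-5\rho}(\pp')$,
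\[
|F'|\la\delta^2,\qquad|U'-U-v\mathbf 1_{t>0}|\la\delta^2 .
\]
The set $\{t<0<t'\}$ has thickness $\la\delta$, so the $L^2$ norm of $w$ on it is $\la\delta^{3/2}$. Using \eqref{close} and Lemma \ref{compare}, we arrive at
\begin{equation}\label{new}
\|w'\|_{L^2(Q^+_{r-5\rho}(\pp'))}\la\delta^{1+\eta},\qquad\cD(\pp',r-5\rho)\la\delta .
\end{equation}

\smallskip
\emph{Step 4: the new excess.} From now on, coordinates and cylinders refer to $\pp'$. Apply \eqref{energy} to $\pp'$, with a cutoff $\chi$ between $Q_{r-8\rho}$ and $Q_{r-7\rho}$. The term with $F'$ is $\la\delta^3$.

By \eqref{basic}, \eqref{new} and the trace inequality, each slice of $w'$ in $Q^+_{r-5\rho}$ has squared $L^2$ norm $\lesssim\|w'\|\|w'\|_{H^1}\la\delta^{2+\eta}$. Hence
\[
\int_{t>\delta^3}|S'||w'||\nabla\chi|\la\|S'\|_+\,\|w'\mathbf 1_{t>\delta^3}\|_-\la\delta^{2+\eta/2}.
\]
In case (C) there is no other term.

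In case (L), the region $0<t<\delta^3$ contributes $\la\delta^{5/2}$, because $\|S'\|\lesssim1$. For the region $t<0$, put $\ell=\delta^{1/M}$. Suppose that some $x\in\Gamma(u)\cap Q_{r-6\rho}$ had $t<-\ell$. Then a ball $B_{c'\ell}(x)$, with $c'>0$ fixed, would lie in $Q_{r-5\rho}\cap\{t<0\}$, where $u=w'$. By \eqref{nondeg} and \eqref{new}, we would have $(c')^M\delta\la\delta^2$. This is false for large $m_*$ and $\lambda$.

So the connected set $Q_{r-6\rho}\cap\{t<-\ell\}$ does not meet $\Gamma(u)$. Since $u$ vanishes on an open part of this set, it vanishes on all of it. For large $m_*$, Lemma \ref{flux} now applies, with $\lambda^C\delta$ in place of $\delta$. It bounds the contribution of $\{t<0\}$ by $\la\ell^{1/8}\delta^2$.

Choose $\vartheta=\frac18\min\{\eta/2,1/(8M)\}$. We have shown that $\cD(\pp',r-8\rho)\la\delta^{1+4\vartheta}$. For large $m_*$ and $\lambda$, it follows that
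\[
\cD(\pp',r-8\rho)\le\delta^{1+2\vartheta}\le(\lambda')^{-m-1}.\qedhere
\]
\end{proof}

\section{Smoothness of the Yield Surface}\label{sec:smooth}

\begin{proof}[Proof of Theorem \ref{core}]
For $\pp_0$ we have $F=0$ over $B_1'$. Put $Y(r)=\int_{Q_r}e$. By \eqref{energy} and Ne\v cas' inequality on $Q_r\cap\{s>-2h_0\}$,
\begin{equation}\label{start}
Y(r')\lesssim\frac{\eps}{r-r'}\big(1+Y(r)^{1/2}\big)\qquad(3/4\le r'<r\le7/8).
\end{equation}
The absorption lemma gives $\cD(\pp_0,3/4)\lesssim\eps^{1/2}$.

Fix $m_0\ge\max\{m_*,42,2k+2\}$. Then take $\lambda_0\ge\lambda_*(m_0)$ large, and finally $\eps$ so small that $\cD(\pp_0,3/4)\le\lambda_0^{-m_0}$. Define
\[
\lambda_{j+1}=\lambda_j^{1+\vartheta},\qquad r_0=3/4,\qquad r_{j+1}=r_j-8\lambda_j^{-1/4}.
\]
For large $\lambda_0$ we have $r_j\ge5/8$ and $\sum\lambda_j^{-1}\le c_1$. Put $m_{j+1}=m_j+1$ if $\lambda_{j+1}\ge\lambda_*(m_j+1)$, and $m_{j+1}=m_j$ otherwise. Then $m_j\to\infty$.

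Proposition \ref{improve} and \eqref{smoothing} produce profiles with
\[
\cD(\pp_j,r_j)\le\lambda_j^{-m_j},\qquad|\pp_{j+1}-\pp_j|_l\le A_l\lambda_{j+1}^{\,l-m_j/2}\quad\text{for all }l .
\]
Since $m_j\ge42$, the second bound shows that $\pp_{j+1}$ is $\lambda_{j+1}$-admissible, so the induction continues. Since $m_j\to\infty$, the profiles converge in every $C^l$ to a profile $\pp$. It satisfies $|\pp-\pp_0|_k\le A_k\sum\lambda_j^{-1}$, which is at most $\eps'$ for large $\lambda_0$. By \eqref{basic}, $u=U$ and $F=0$ in $Q_{1/2}(\pp)$.
\end{proof}

In the conclusion of Theorem \ref{core}, $\Theta$ is smooth across $t=0$, and it converges smoothly to $T_0$ as $\eps\to0$. It satisfies $|\Sigma|=1$ on $\{t=0\}$. So for small $\eps$, $|\Sigma|-1$ has the sign of $t$ and $\nabla|\Sigma|\neq0$ on $\{t=0\}$. Hence $u$ is classical in $Q_{1/2}$, with stress $\Theta$.

\begin{proof}[Proof of Theorem \ref{ThmA}]
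Take a chart of type (L). For small $\eps$, \eqref{flat} shows that $u$ is a rigid motion on $\{s\le-2h_0\}$. This motion is within $O(\eps)$ of the rigid motion of $u_0$. Subtract it and apply Theorem \ref{core}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
It suffices to consider a sequence of solutions $u_k\to u_0$ in $L^2(O)$ and to prove the conclusions for large $k$. Take disjoint charts of type (C) around the components $\Gamma_\iota$ of $\D K$, with a common $h_0$. For $|a|<2$, let $K_a$ be the domain bounded by the surfaces $\{s=a\}$, so that $\overline{K_0}=K$. Rigid motions of one $K_a$ extend uniquely to all of them.

Since $(\sigma_k-\sigma_0):E(u_k-u_0)\ge|E(u_k-u_0)|^2$, the argument for \eqref{start} and Korn's inequality give $u_k\to u_0$ in $H^1(K_1)$.

\smallskip
\emph{Step 1: a constrained problem.} Let $\tilde u_k$ minimize $\cJ$ on $K_1$ among the divergence-free fields that equal $u_k$ on $\D K_1$ and are rigid on $K_{-2h_0}$.

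Cut off $u_k-u_0$ in each collar $\{0<s<1\}$ and correct its divergence there. The flux condition makes this possible. We obtain divergence-free fields $v_k\to0$ in $H^1$ that vanish on $K$ and equal $u_k-u_0$ on $\D K_1$. Then $u_0+v_k$ is a competitor. Since $u_k$ is the unconstrained minimizer,
\[
\tfrac12\|E(\tilde u_k-u_k)\|^2\le\cJ(\tilde u_k)-\cJ(u_k)\le\cJ(u_0+v_k)-\cJ(u_k)\to0 .
\]
So $\tilde u_k\to u_0$ in $H^1(K_1)$.

The Euler--Lagrange equation provides $\tilde\sigma_k=E\tilde u_k+\tilde Z_k$, as in \eqref{problem}, with
\begin{equation}\label{EL}
\int\tilde\sigma_k:E\phi=\int f\cdot\phi
\end{equation}
for all divergence-free $\phi\in H_0^1(K_1)$ that are rigid on $K_{-2h_0}$. In particular, $\tilde u_k$ is a weak solution in each collar $\{-2h_0<s<1\}$. After subtracting its rigid motion, we may apply Theorem \ref{core}. Thus $\tilde u_k$ is classical in each collar $\{|s|<1/4\}$, with stresses $\Theta_k^\iota$ converging smoothly to $T_0$. It is rigid exactly on the domain bounded by the new surfaces $\{t=0\}$.

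\smallskip
\emph{Step 2: a stress in the plug.} Let $\chi_\iota$ be a function of $s$ on the $\iota$-th collar, equal to $1$ for $s\ge-1/8$ and to $0$ for $s\le-1/5$. For constants $c_\iota$, define on $K_{1/4}$
\[
T_k'=T_0+\sum_\iota\chi_\iota(\Theta_k^\iota-T_0+c_\iota I),\qquad G_k=\dv T_k'+f .
\]
The field $G_k$ is supported in $K_{-1/10}$. For a rigid motion $R$, let $\Phi_\iota(R)$ be its flux through $\Gamma_\iota$. Then
\begin{equation}\label{balance}
\int G_k\cdot R=\sum_\iota\int_{\{s=1/8\}_\iota}(\Theta_k^\iota-T_0)\nu\cdot R+\sum_\iota c_\iota\Phi_\iota(R).
\end{equation}

Suppose that all the fluxes $\Phi_\iota(R)$ vanish. Then $R|_{K_{1/8}}$ extends to a divergence-free $\phi\in H^1_0(K_{1/4})$. Inserting it in \eqref{EL} gives
\[
\sum_\iota\int_{\{s=1/8\}_\iota}\Theta_k^\iota\nu\cdot R=-\int_{K_{1/8}}f\cdot R .
\]
The same identity holds for $T_0$. So the first sum in \eqref{balance} vanishes on the common kernel of the $\Phi_\iota$. We can therefore choose $c_\iota\to0$ so that $G_k$ is orthogonal to all rigid motions. Moreover $G_k\to0$ uniformly.

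The $L^1$ inequality of Section \ref{sec:prelim} now gives $|\int G_k\cdot\phi|\lesssim\|G_k\|_{L^\infty}\|E\phi\|_{L^1(K_{-1/10})}$. By the Hahn--Banach theorem, there are symmetric tensors $C_k$, vanishing outside $K_{-1/10}$, with $\dv C_k=-G_k$ and $\|C_k\|_{L^\infty}\to0$.

The stress $T_k'+C_k$ is in equilibrium. On $K_{-1/10}$ it converges uniformly to $T_0$, and $|\sigma_0|<1$ on the closure of that set. In the rest of $K_{1/4}$ it equals $\Theta_k^\iota+c_\iota I$. So for large $k$ it satisfies \eqref{problem} with $\tilde u_k$. In the fluid part of each collar it agrees with the stress of Step 1, after a constant is added to the pressure.

Hence $\tilde u_k$ is a weak solution in all of $K_1$. Minimizers with given boundary values are unique, so $u_k=\tilde u_k$. This proves the theorem with $O_K=K_{1/4}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorC}]
The Poiseuille flow $u_0$ is classical. Its stress is $T_0=-2f_1x_d\,e_1\odot e_d$ in the channel and $T_0=-f_1\,e_1\odot(0,x_2,x_3)$ in the pipe. In the periodic quotient, its plug $K$ is a compact subset of $\Omega_0$.

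Take admissible sets with $\eps\to0$. Let $u_k$ be the corresponding minimizers of $\cJ$ among divergence-free fields in $H_0^1$, extended by zero. They are bounded in $H^1$, and their weak limits belong to $H_0^1(\Omega_0)$. Every compactly supported divergence-free field in $\Omega_0$ is eventually a competitor, and such fields are dense. By lower semicontinuity and uniqueness, $u_k\to u_0$ in $L^2$.

By incompressibility and the no-slip condition, the fluxes of $u_k$ and $u_0$ through each component of $\D K$ vanish. Theorem \ref{ThmB} applies in a fixed neighborhood of $K$.
\end{proof}

\end{document}
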